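\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Main Question}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title{Unipotent models of degenerate principal series and Artin $L$-factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider functionals on degenerate principal series of split $p$-adic groups that transform by a character of a unipotent subgroup. We prove that their normalized values on the spherical vector are finite products of Artin $L$-factors. The subgroup and the character are arbitrary, and the model need not be unique or of finite multiplicity. We require only that the orbit carrying the functional not move in a family of such orbits, and this condition cannot be dropped. For unique models all the factors are centered at $1/2$. The proof uses Eisenstein series on elliptic curves over finite fields.
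\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

We will determine the shape of the unramified computation for functionals on degenerate principal series that transform by a character of a unipotent subgroup. After multiplication by a factor depending only on the representation, the value of such a functional on the spherical vector is the reciprocal of a polynomial, and is a finite product of Artin $L$-factors.

Three known computations show the pattern. Write $\zeta(s)=(1-q^{-s})^{-1}$. The Whittaker functional on a principal series takes the value $\prod_{\alpha>0}\zeta(\langle s,\alpha^\vee\rangle+1)^{-1}$ on the spherical vector \cite{cs}. For the Siegel parabolic subgroup of $Sp_{2n}$, with $n$ even, and the character given by a unimodular quadratic form with discriminant character $\chi$, the value is \cite{shimura}
\begin{equation}\label{siegel}
\frac{L(s+\frac12,\chi)}{\zeta(s+\frac{n+1}2)\prod_{i=1}^{n/2}\zeta(2s+2i-1)}.
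\end{equation}
For the Heisenberg parabolic subgroup of $G_2$ and the character given by an unramified cubic algebra $K$, it is \cite{jr,xiong,hrs}
\begin{equation}\label{gtwo}
\frac{\zeta_K(s+\frac12)/\zeta(s+\frac12)}{\zeta(s+\frac32)\,\zeta(2s+1)\,\zeta(3s+\frac32)}.
\end{equation}
Each denominator depends only on the parabolic subgroup, and each numerator is the $L$-factor of an Artin representation.

Such values are the input to the Hecke algebra method of Brubaker, Bump and Friedberg \cite{bbf}. When a functional is unique, its value on the spherical vector determines how the intertwining operators act on it, and hence how the Iwahori--Hecke algebra acts. The Bessel model is treated this way in \cite{bbf}, using the value found in \cite{bff}, and it is proposed there to extend the theory to the generalized Gelfand--Graev representations of Kawanaka \cite{kawanaka}. For these, and for Fourier coefficients of Eisenstein series in general, the values have been computed one family at a time.

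Let $G$ be a split, simply connected semisimple group over a number field $k$, with Borel subgroup $B=TU$ and Weyl group $W$. Let $P\supset B$ be a parabolic subgroup with Levi factor $M\supset T$. Let $\omega_j$ $(j\in J)$ be the fundamental weights that are characters of $P$, and put $X=P\backslash G$. Fix a closed subgroup $N\subset U$ and a homomorphism $\xi:N\to\mathbb{G}_a$, both defined over $k$.

A point $y\in X$, or its orbit $yN$, is \emph{relevant} if $\xi$ is trivial on the stabilizer $N_y$. These are the orbits that can carry a functional. We call a relevant orbit \emph{discrete} if it has a Zariski open neighborhood meeting only finitely many relevant orbits over $\bar k$. There are three basic sources of discrete orbits.
\begin{enumerate}
\item A dense relevant orbit is discrete, whatever the other orbits are. This covers the Jacquet integral for every character, generic or not, of the unipotent radical of any parabolic subgroup.
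\item If $N=U$, then every relevant orbit is discrete.
\item If $(N,\xi)$ defines the generalized Gelfand--Graev representation of a nilpotent element in the Richardson orbit of $P$, then every relevant orbit is discrete (Lemma~\ref{richardson}).
\end{enumerate}

Let $v$ be a finite place of $k$ and put $F=k_v$, with integers $\OO$, uniformizer $\varpi$ and residue cardinality $q$. Let $\psi$ be a character of $F$ with conductor $\OO$. For $s\in\mathbb{C}^J$ let $I(s)$ be the normalized induction of $\prod_j|\omega_j|^{s_j}$ from $P(F)$, with spherical vector $\phi_s^\circ$. For a relevant point $x\in X(k)$ with representative $\dot x\in G(k)$, set
\[
\W_x(s)=\int_{N_x(F)\backslash N(F)}\phi_s^\circ(\dot xu)\,\psi(\xi(u))^{-1}\,du,
\]
where the integral points have volume $1$. For almost all $v$ this does not depend on $\dot x$. It converges for $\mathrm{Re}(s)$ large and is a rational function of the $z_j=q^{-s_j}$. It is the unramified Euler factor of the contribution of $xN$ to the $(N,\xi)$-Fourier coefficient of the Eisenstein series.

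The common denominator comes from the dual group. Let $\check{\mathfrak u}=\bigoplus_\mu\check{\mathfrak u}_\mu$ be the nilradical of the dual parabolic subalgebra, where $\check{\mathfrak u}_\mu$ is spanned by the root spaces of the coroots $\alpha^\vee$ with $(\langle\omega_j,\alpha^\vee\rangle)_j=\mu$. Let $n_{\mu,h}$ be the multiplicity in $\check{\mathfrak u}_\mu$ of the $(2h+1)$-dimensional irreducible representation of a principal $\mathfrak{sl}_2$ in the dual of $M$. The usual normalizing factor of the Eisenstein series is
\begin{equation}\label{zdef}
Z(s)=\prod_{\mu,h}\zeta(\mu\cdot s+h+1)^{n_{\mu,h}}.
\end{equation}

\begin{question}
For which $(P,N,\xi,x)$ is $Z(s)\W_x(s)$ a product of $L$-factors, and what kind of $L$-factors can occur?
\end{question}

\begin{theorem}\label{main}
Let $x\in X(k)$ lie in a discrete relevant orbit. There are finitely many pairs $(\mu,a)$, with $0\ne\mu\in\mathbb{Z}_{\geq0}^J$ and $a\in\frac12\mathbb{Z}$, and virtual Artin representations $\sigma_{\mu,a}$ of $\mathrm{Gal}(\bar k/k)$, such that for almost all $v$
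\[
Z(s)\,\W_x(s)=\prod_{\mu,a}L_v(\mu\cdot s+a,\ \sigma_{\mu,a}),
\]
and each factor on the right is the reciprocal of a polynomial.
\end{theorem}

Thus $Z\W_x$ is a finite product of factors $(1-\varepsilon q^{-a}z^\mu)^{-1}$ with $\varepsilon$ a root of unity. A priori the coefficients of $\W_x$ count points on the boundary of a compactification of $xN$, and these varieties need not have Tate cohomology. The theorem says that all the other cohomology cancels. For an orbit that is not discrete, an elliptic curve can survive (Example~\ref{elliptic}). The theorem also gives a general test vector statement.

\begin{corollary}
For almost all $v$, the function $1/\W_x$ is regular wherever $Z$ is. In particular, $\W_x$ has no zeros in the region $\mathrm{Re}(s_j)\geq0$, $j\in J$.
\end{corollary}

More can be said for unique models. Let $\bar P$ be the opposite of $P$. We say that $(N,\xi)$ is a \emph{unique model for $P$} if it has exactly one relevant orbit on $P\backslash G$ and exactly one on $\bar P\backslash G$. This holds for the generalized Gelfand--Graev representation of an even nilpotent element and its Jacobson--Morozov parabolic subgroup, and more generally whenever both moment maps are birational onto the closure of the nilpotent orbit (Lemma~\ref{richardson}).

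\begin{theorem}\label{unique}
If $(N,\xi)$ is a unique model for $P$, then only $a=\frac12$ occurs in Theorem~\ref{main}. For almost all $v$, the function $\W_x$ is a polynomial in $z$, and
\[
\W_x(s)=Z(s)^{-1}\prod_\mu L_v(\mu\cdot s+\tfrac12,\ \sigma_{\mu,1/2}).
\]
\end{theorem}

Since the factors on the right must cancel poles of $Z$, few possibilities remain. For maximal parabolic subgroups this leads to a closed formula. Let $e\in\mathfrak g_{-2}(k)$ be an even nilpotent element, where $\mathfrak g=\bigoplus\mathfrak g_i$ is its Jacobson--Morozov grading. Let $P$ have Lie algebra $\mathfrak g_{\geq0}$, let $N$ be its unipotent radical, and let $\xi$ be given by the Killing pairing with $e$.

\begin{theorem}\label{maximal}
Suppose that $G$ is simple and that $P$ is maximal and attached to a long simple root. Let $\mathcal L\subset\mathbb{P}(\mathfrak g_2)$ be the closed $M$-orbit, let $\delta=\dim\mathcal L$, and let $\mathcal L_e$ be the hyperplane section defined by $e$. Then for almost all $v$
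\[
\W_x(s)=\frac{L_v(s+\frac12,\sigma_e)}{Z(s)},\qquad
\sigma_e=\mathrm{coker}\big(H^{\delta-1}(\mathcal L)\to H^{\delta-1}(\mathcal L_e)\big)\big(\tfrac{\delta-1}2\big),
\]
and $\sigma_e=0$ if $\delta$ is even.
\end{theorem}

We do not identify the $\sigma_{\mu,a}$ outside this case. We also do not treat the finitely many bad places, or models that involve the reductive part of a stabilizer.

The proof of Theorem~\ref{main} is global. We first write $Z\W_x$ as a possibly infinite product of binomials with exponents of either sign. Its Euler product over an elliptic curve $C$ over a finite field is then a product of zeta functions of $C$. Eisenstein series show that this Euler product is a rational function whose degree is bounded independently of $C$, so it depends on the Frobenius eigenvalue of $C$ through a Laurent polynomial. This is only possible if the original product is finite and all its binomials lie in the denominator.

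Earlier evaluations of $\W_x$ treat particular families. Besides those cited above we mention the Gindikin--Karpelevich formula \cite{casselman}, Karel's work on $E_7$ \cite{karel}, and the recent paper \cite{hl}. The separate question of when a Fourier coefficient is Eulerian is studied in \cite{ggkps}. Our point count follows Denef \cite{denef} and Chambert-Loir and Tschinkel \cite{clt}. The description of $Z$ by $\mathfrak{sl}_2$-strings and the cancellation in Lemma~\ref{nodenoms} are known; see \cite{kks,hegde}. Global arguments for local identities go back at least to Shahidi \cite{shahidi}. Curves are used to compute unramified functions in \cite{fgv,sw}, through perverse sheaves, and Frobenius eigenvalues are treated as variables in \cite{schiffmann,mellit}. We know of no earlier use of a uniform degree bound to obtain a product formula of this kind.

\section{The local integral as a point count}

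Fix a relevant point $x\in X(k)$ and put $Y=xN$. Since $N$ is unipotent, there is an isomorphism $Y\simeq\mathbb{A}^n$ under which the invariant volume form is the standard one and $N\simeq N_x\times Y$. Define $Q:Y\to\mathbb{G}_a$ by $Q(xu)=\xi(u)$.

Let $V_j$ be a fundamental representation, with $G$ acting on the right, that contains a vector $v_j$ with $v_jp=\omega_j(p)^{-1}v_j$ for $p\in P$. Give it the sup norm of a Chevalley lattice in which $v_j$ is primitive. If $\sum_j\rho_j\omega_j$ is half the sum of the roots in the radical of $P$, then
\begin{equation}\label{norms}
\phi_s^\circ(g)=\prod_j\|v_jg\|^{-s_j-\rho_j}.
\end{equation}
Take $\dot x=\dot wu_0$ with $\dot w\in G(\mathbb{Z})$ representing an element of $W$ and $u_0\in U(k)$. For $u\in N$, the coordinate of $v_j\dot xu$ along $v_j\dot w$ equals $1$. The map $xu\mapsto(v_j\dot xu)_j$ is a closed immersion of $Y$, because orbits of unipotent groups in affine varieties are closed.

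By Hironaka's theorem there is a smooth projective $k$-variety $\bar Y\supset Y$ whose boundary $\bigcup_iD_i$ is a divisor with strict normal crossings, and to which $Y\to X$ and $Q:Y\to\mathbb{P}^1$ extend as morphisms. Let $b_{ij}\geq0$, $r_i\geq0$ and $\kappa_i$ be the orders of the poles along $D_i$ of $v_j\dot xu$, of $Q$, and of the volume form. Since the map above is a closed immersion, each vector $(b_{ij})_j$ is nonzero. In particular, the boundary maps to the complement of $Y$ in $X$. Put
\[
T_i=q^{\kappa_i-1}\prod_j(q^{-\rho_j}z_j)^{b_{ij}}.
\]

All of this spreads out over the ring $\OO_S$ of $S$-integers for some finite set of places $S$, and we may assume that the nonzero $r_i$ are units in $\OO_S$. We will enlarge $S$ finitely many times. A finite field is \emph{good} if it is given with a homomorphism from $\OO_S$, and a local field is good if its ring of integers is. The integral $\W_x$ makes sense over any good local field.

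For $y\in\bar Y(\FF)$ let $I(y)=\{i:y\in D_i\}$. Put $\mathrm{wt}(y)=0$ if $\sum_{i\in I(y)}r_i\geq2$, and otherwise
\[
\mathrm{wt}(y)=\prod_{i\in I(y),\,r_i=0}\frac{(q-1)T_i}{1-T_i}\prod_{i\in I(y),\,r_i=1}(-T_i).
\]

\begin{proposition}\label{count}
Over a good local field with residue field $\FF$, the points of $Y(F)$ that reduce to $y\in\bar Y(\FF)$ contribute $q^{-n}\mathrm{wt}(y)$ to $\W_x$. Hence
\begin{equation}\label{countformula}
\W_x=q^{-n}\sum_{y\in\bar Y(\FF)}\mathrm{wt}(y).
\end{equation}
This depends only on $\FF$, and it is a power series in $z$ with constant term $1$.
\end{proposition}

\begin{proof}
The points of $\bar Y(F)$ reducing to $y$ form a polydisc $(\varpi\OO)^n$, with coordinates that include local equations $y_i$ for the $D_i$ with $i\in I(y)$. On it we have $\|v_j\dot xu\|=\prod|y_i|^{-b_{ij}}$, and the measure is $\prod|y_i|^{-\kappa_i}dy$. So the integral of $\phi_s^\circ$ over the shell $\mathrm{ord}(y_i)=e_i\geq1$ is $q^{-n}\prod_i(q-1)T_i^{e_i}$.

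It remains to average $\psi(Q)^{-1}$ over the shell. If $r_i=0$ for all $i\in I(y)$, then $Q$ is integral and the average is $1$. Otherwise $Q=\eta\prod y_i^{-r_i}$ with $\eta$ a unit, and $Q$ has valuation $-r$, where $r=\sum r_ie_i$. Choose $i$ with $r_i>0$. If $r\geq2$, then replacing $y_i$ by $y_i(1+\varpi^{r-1}a)$ with $a\in\OO$ changes $Q$ by $-r_i\varpi^{r-1}aQ$ modulo $\OO$. Averaging over $a$ gives $0$. If $r=1$, then $Q\equiv\eta(0)/y_i$ modulo $\OO$, and the average is $-1/(q-1)$. Summing over the shells gives the result.
\end{proof}

We write $\F_{x,\FF}(z)$ for $Z\W_x$ computed with residue field $\FF$.

\section{Intertwining operators and the normalizing factor}

Let $W^M$ be the set of $w\in W$ that keep the positive roots of $M$ positive. Its longest element $w^*$ carries $M$ to the Levi factor of the standard parabolic subgroup $P'$ conjugate to $\bar P$. We regard $I(s)$ as a subrepresentation of an unramified principal series and write $\A_w$ for the standard unnormalized intertwining operator.

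For a positive root $\alpha$ outside $M$, put $\mu_\alpha=(\langle\omega_j,\alpha^\vee\rangle)_j$ and $h_\alpha=-\langle\rho_M,\alpha^\vee\rangle$, where $\rho_M$ is half the sum of the positive roots of $M$. For $w\in W^M$, the operator $\A_w$ carries $\phi^\circ_s$ to $c_w(s)$ times the spherical vector, where \cite{casselman}
\[
c_w(s)=\prod_{\alpha>0,\ w\alpha<0}\frac{\zeta(\mu_\alpha\cdot s+h_\alpha)}{\zeta(\mu_\alpha\cdot s+h_\alpha+1)}.
\]

\begin{lemma}\label{nodenoms}
For $w\in W^M$, the function $Zc_w$ is a product of factors $\zeta(\mu\cdot s+h)$ with nonnegative exponents. Moreover $Zc_{w^*}=\prod_{\mu,h}\zeta(\mu\cdot s-h)^{n_{\mu,h}}$.
\end{lemma}

\begin{proof}
Fix $\mu$. Let $\mathfrak y_h\subset\check{\mathfrak u}_\mu$ be the span of the root spaces of the $\alpha^\vee$ with $w\alpha<0$ and $h_\alpha=h$. The exponent of $\zeta(\mu\cdot s+h+1)$ in $Zc_w$ is $\dim\mathfrak y_{h+1}-\dim\mathfrak y_h+n_{\mu,h}$.

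Let $f$ be the sum of the negative simple root vectors in the dual of $M$. If $w\alpha<0$ and $\beta$ is a simple root of $M$, then $w(\alpha^\vee-\beta^\vee)$ is negative. So $\mathrm{ad}(f)$ maps $\mathfrak y_h$ to $\mathfrak y_{h+1}$. Its kernel on $\mathfrak y_h$ has dimension at most $n_{\mu,h}$, so the exponent is nonnegative. For $w=w^*$ all the roots occur, and the product telescopes along each $\mathfrak{sl}_2$-string.
\end{proof}

From now on we fix positive integers $c_j$ and restrict to the line $z_j=t^{c_j}$. Let $K_1$ be the kernel of $G(\OO)\to G(\FF)$.

\begin{lemma}\label{levelone}
Let $\phi\in I(s)$ be fixed by $K_1$, with restriction to $G(\OO)$ independent of $s$. For $w\in W^M$ and $g\in G(\OO)$, the value $\A_w\phi(g)$ is a rational function of $t$ that is bounded as $t\to\infty$. Its denominator divides $\prod_{\alpha>0,\,w\alpha<0}(1-q^{-h_\alpha}t^{\mu_\alpha\cdot c})$.
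\end{lemma}

\begin{proof}
Factor $\A_w$ into rank one operators, one for each $\alpha>0$ with $w\alpha<0$. Each acts on $K_1$-fixed vectors, which we identify with functions on $B(\FF)\backslash G(\FF)$. Split its integral over $F$ into the part over $\OO$ and the rest. The first part is a finite Hecke operator and does not depend on $t$. The second is the scalar $(1-q^{-1})T/(1-T)$, where $T=q^{-h_\alpha}t^{\mu_\alpha\cdot c}$.
\end{proof}

\section{Eisenstein series on elliptic curves}\label{eisenstein}

Let $\FF$ be a good finite field with $q$ elements, and let $C$ be an elliptic curve over $\FF$ with origin $o$. Consider the Euler product over its closed points
\[
\Pi_x(t)=\prod_{y\neq o}\F_{x,\FF(y)}\big((t^{c_j\deg y})_j\big).
\]
We call a family of functions of $t$, indexed by the pairs $(\FF,C)$, \emph{bounded} if there are an integer $\Delta$ and a finite product $D(q,t)$ of binomials $1-q^at^b$, with $a\in\frac12\mathbb{Z}$ and $b\geq1$, such that $D(q,t)$ times any member is a polynomial of degree at most $\Delta$. Here $\Delta$ and the exponents $a,b$ must not depend on $(\FF,C)$. Sums and products of bounded families are bounded.

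\begin{proposition}\label{bounded}
If $xN$ is discrete, then after enlarging $S$ the family $\Pi_x$ is bounded.
\end{proposition}

\begin{proof}
We use descending induction on $\dim xN$, for all number fields at once. Choose an $N$-stable open neighborhood $\Omega$ of $x$, defined over $k$, that contains only finitely many relevant orbits. After shrinking $\Omega$, each of the other relevant orbits in it has $x$ in its closure. These orbits are discrete and have larger dimension. Let $x_iN$ represent their Galois conjugacy classes, with $x_i$ rational over the field of definition $k_i$ of its orbit.

Enlarge $S$ so that the proposition holds for the $x_i$, and so that for every field $E$ over $\OO_S$, each point of $\Omega(E)$ satisfies exactly one of the following conditions:
\begin{itemize}
\item it lies in $xN(E)$;
\item it lies in $x_iN(E)$, for a unique $i$ and a unique $\OO_S$-homomorphism from the $S$-integers of $k_i$ to $E$;
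\item it is fixed by a one-parameter subgroup $a\mapsto\exp(aH)$ of $N$ over $E$ on which $\xi$ is a nonzero linear function.
\end{itemize}
This holds in characteristic zero, and it spreads out by constructibility.

Now let $E=\FF(C)$, with adele ring $\mathbb{A}$. The invariant differential on $C$ has no zeros or poles. So it defines a character $\psi$ of $\mathbb{A}/E$ with conductor $\OO_y$ at every place $y$, and the measure giving each $\OO_y$ volume $1$ gives $\mathbb{A}/E$ volume $1$.

Define a section $\phi=\bigotimes\phi_y$ as follows. For $y\neq o$, let $\phi_y$ be spherical. Let $\phi_o$ be the spherical vector times the characteristic function of the set of points of $X(E_o)$ with the same reduction as $x$. Let $\mathcal E(g,t)$ be the Eisenstein series of $\phi$, let $Z^o(t)$ be the product of the factors \eqref{zdef} over all $y\neq o$, and put
\[
\mathcal P(t)=Z^o(t)\int_{N(E)\backslash N(\mathbb{A})}\mathcal E(u,t)\,\psi(\xi(u))^{-1}\,du.
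\]
We will use two standard facts. First, $\mathcal E$ is a rational function of $t$ with values in automorphic forms, and it equals the Eisenstein series for $P'$ formed from $\A_{w^*}\phi$ \cite[\S2]{bl}. Second, its constant term along $B$ is $\sum_{w\in W^M}\A_w\phi$, and its cuspidal components along all other standard parabolic subgroups, including $G$, vanish \cite[II.1.7]{mw}.

We first show that $\mathcal P$ is bounded. Let $\alpha$ and $q/\alpha$ be the Frobenius eigenvalues of $C$. The zeta function of $C\setminus\{o\}$ is
\begin{equation}\label{zetao}
\zeta_C^o(T)=\frac{(1-\alpha T)(1-q\alpha^{-1}T)}{1-qT}.
\end{equation}
By Lemma~\ref{nodenoms}, the places $y\neq o$ contribute to $Z^o\A_w\phi$ a fixed product of functions $\zeta_C^o(q^{-h}t^b)$ with nonnegative exponents. Together with Lemma~\ref{levelone}, this gives a fixed product of binomials $D$ such that the constant term of $DZ^o\mathcal E$ along $B$ is holomorphic on $\mathbb{C}^\times$. If $DZ^o\mathcal E$ had a pole in $\mathbb{C}^\times$, its leading Laurent coefficient would be a nonzero automorphic form with all cuspidal components zero. There is no such form \cite[I.3.7]{mw}. So $D\mathcal P$ is holomorphic on $\mathbb{C}^\times$.

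To control $t=0$ and $t=\infty$, note that if $v\ne0$ is a rational vector in a representation of $G$ and $u\in U(\mathbb{A})$, then $\prod_y\|vu\|_y\geq1$. Indeed, $U$ acts by unitriangular matrices, so $u$ does not change the first nonzero coordinate of $v$, and the product formula applies. By \eqref{norms}, each term of the spherical Eisenstein series at $u\in U(\mathbb{A})$ therefore decreases as the real parameter moves out into the cone of convergence. Hence $\mathcal P$ stays bounded in absolute value as $t\to0$.

As $t\to\infty$, the parameter of $\A_{w^*}\phi$ moves out into the cone of convergence for $P'$. The same estimate, the functional equation and Lemma~\ref{levelone} show that $\mathcal P(t)$ is at most a constant times the contribution of the places $y\ne o$ to $Z^oc_{w^*}$. By Lemma~\ref{nodenoms} and \eqref{zetao}, this is $O(|t|^{\Delta_1})$ with $\Delta_1=\sum n_{\mu,h}\,\mu\cdot c$. The implied constant may depend on $C$, but $\Delta_1$ does not. So $D\mathcal P$ is a polynomial of degree at most $\deg D+\Delta_1$.

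Next we unfold $\mathcal P$ for small $t$ as a sum over $X(E)/N(E)$. Orbits outside $\Omega$ contribute nothing, because they miss the support of $\phi_o$. An orbit of the third kind above contributes nothing, because $\psi\circ\xi$ is nontrivial on its adelic stabilizer. A homomorphism from the $S$-integers of $k_i$ to $E$ takes values in $\FF$, and each remaining orbit gives an Euler product. Thus
\[
\mathcal P(t)=q^{-n}\,\Pi_x(t)+\sum_i\gamma_i(t)\,\Pi_{x_i}(t),
\]
where the sum runs over the indices $i$ together with their homomorphisms to $\FF$. The coefficients are the local integrals at $o$. By Proposition~\ref{count}, each is the part of the sum \eqref{countformula} for its orbit coming from the points that map to the reduction of $x$ in $X$. For the orbit $xN$ there is only one such point, and it gives $q^{-n}$. The $\gamma_i$ are bounded by the shape of $\mathrm{wt}(y)$, and the $\Pi_{x_i}$ are bounded by induction. Hence $\Pi_x$ is bounded.
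\end{proof}

\section{Proof of Theorem~\ref{main}}

Fix a place $v\notin S$ with residue field $\FF_q$. We use $l$-adic cohomology for a fixed prime $l$ that is not invertible outside $S$, and we identify $\bar{\mathbb{Q}}_l$ with $\mathbb{C}$. The strata of $\bar Y$ are the sets on which $I(y)$ is constant. Let $\Gamma\subset\mathbb{C}^\times$ be generated by $q^{1/2}$ and the Frobenius eigenvalues on the compactly supported cohomology of the strata. By Deligne \cite{deligne}, $|\gamma|\in q^{\mathbb{Z}/2}$ for all $\gamma\in\Gamma$.

Let $\mathrm{ev}_d:\mathbb{Z}[\Gamma]\to\mathbb{C}$ be the ring homomorphism $[\gamma]\mapsto\gamma^d$. An element killed by $\mathrm{ev}_d$ for all large $d$ is zero, by Vandermonde's determinant. By \eqref{countformula} and the Lefschetz trace formula, there is a series $\mathbf F\in\mathbb{Z}[\Gamma][[z]]$ with constant term $1$ such that $\mathrm{ev}_d(\mathbf F)=\F_{x,\FF_{q^d}}$ for all $d$. By induction on the degree, it factors uniquely as
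\begin{equation}\label{factor}
\mathbf F=\prod_{\mu\neq0}\ \prod_{\gamma\in\Gamma}\big(1-[\gamma]z^\mu\big)^{-m(\mu,\gamma)},
\end{equation}
where the $m(\mu,\gamma)$ are integers and only finitely many are nonzero for each $\mu$.

\begin{proposition}\label{finite}
All the $m(\mu,\gamma)$ are nonnegative, and their sum is bounded independently of $v$.
\end{proposition}

\begin{proof}
Restrict to the line $z_j=t^{c_j}$ and put $m_c(b,\gamma)=\sum_{\mu\cdot c=b}m(\mu,\gamma)$. We first note that there is a constant $R$, depending on $v$, with
\begin{equation}\label{growth}
\sum_\gamma|m_c(b,\gamma)|\,|\gamma|\leq R^b.
\end{equation}
Indeed, by \eqref{countformula} the coefficient of $t^b$ in $\mathbf F$ is a signed sum of at most $R_0^b$ elements $[\gamma]$, each with $|\gamma|\leq R_0^b$. With a larger constant, the same holds for the coefficients $\Lambda_b$ of $t\mathbf F'/\mathbf F$. Now \eqref{growth} follows from M\"obius inversion, which expresses $b\sum_\gamma m_c(b,\gamma)[\gamma]$ as a signed sum, over divisors $i$ of $b$, of the images of $\Lambda_i$ under $[\gamma]\mapsto[\gamma^{b/i}]$.

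Let $\alpha$ be an indeterminate and set
\[
\mathbf A(\alpha,t)=\prod_{b,\gamma}\big(1-\alpha[\gamma]t^b\big)^{m_c(b,\gamma)},\qquad
\mathbf P(\alpha,t)=D([q],t)\,\frac{\mathbf A(\alpha,t)\,\mathbf A([q]\alpha^{-1},t)}{\mathbf A([q],t)},
\]
with $D$ and $\Delta$ as provided by Proposition~\ref{bounded}. The coefficient of $t^i$ in $\mathbf P$ is a Laurent polynomial in $\alpha$ over $\mathbb{Z}[\Gamma]$, with exponents between $-i$ and $i$.

Let $C$ be an elliptic curve over $\FF_{q^d}$. By \eqref{factor}, its Euler product $\Pi_x$ is $\prod\zeta_C^o(\gamma^dt^b)^{m_c(b,\gamma)}$. So by \eqref{zetao}, applying $\mathrm{ev}_d$ to $\mathbf P$ and setting $\alpha$ equal to a Frobenius eigenvalue of $C$ gives $D(q^d,t)\Pi_x(t)$. This has degree at most $\Delta$.

Every integer prime to $q$ of absolute value at most $2q^{d/2}$ is the trace of Frobenius of an elliptic curve over $\FF_{q^d}$ \cite[Theorem 4.1]{waterhouse}. So the number of available values of $\alpha$ tends to infinity with $d$. For $i>\Delta$, the coefficient of $t^i$ in $\mathbf P$ is therefore killed by $\mathrm{ev}_d$ for all large $d$, and hence is zero. Thus $\mathbf P$ is a polynomial in $t$ and a Laurent polynomial in $\alpha$, with exponents of $\alpha$ between $-\Delta$ and $\Delta$.

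Now apply $\mathrm{ev}_1$ and write $A$ for the image of $\mathbf A$. By \eqref{growth}, for $|t|<1/R$ the product $A(\alpha,t)$ converges to a meromorphic function of $\alpha\in\mathbb{C}$. For $|\alpha|=1$ and $t$ small, the formal identity defining $\mathbf P$ is an identity of convergent series. Fix a small $t$, outside a countable set, so that $D(q,t)\neq0$ and the numbers $(\gamma t^b)^{-1}$ and $q\gamma t^b$ are all distinct. By analytic continuation in $\alpha$, the function $A(\alpha,t)A(q/\alpha,t)$ is a Laurent polynomial on $\mathbb{C}^\times$ with at most $2\Delta$ zeros. Its order at each of $(\gamma t^b)^{-1}$ and $q\gamma t^b$ is $m_c(b,\gamma)$. Hence
\[
m_c(b,\gamma)\geq0\qquad\text{and}\qquad\sum_{b,\gamma}m_c(b,\gamma)\leq\Delta.
\]

The set $S$ in Proposition~\ref{bounded} does not depend on $c$, so this holds for every $c$. Given $\mu$, we can choose $c$ so that $\mu$ is the only solution $\nu\in\mathbb{Z}_{\geq0}^J$ of $\nu\cdot c=\mu\cdot c$. For instance, number $J$ as $1,2,\dots$ and take $c_j=A_0+B_0^j$, with $B_0>\sum\mu_j$ and $A_0$ sufficiently large. So every $m(\mu,\gamma)$ is nonnegative. Taking $c=(1,\dots,1)$ bounds their sum.
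\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{finite}, $Z\W_x$ is the reciprocal of the polynomial $\prod(1-\gamma z^\mu)^{m(\mu,\gamma)}$. By \eqref{countformula}, this polynomial divides $Z^{-1}\prod_i(1-T_i)$, which is a product of binomials $1-q^az^b$ whose exponents do not depend on $v$. Comparing irreducible factors, every $\gamma$ that occurs has the form $\varepsilon q^{-a}$ with $\varepsilon$ a root of unity, and $(\mu,a,\varepsilon)$ lies in a finite set independent of $v$. We have $a\in\frac12\mathbb{Z}$ because $\gamma\in\Gamma$.

It remains to assemble these factors into Galois representations. In the variables $z'_j=q^{-\rho_j}z_j$, both $Z$ and \eqref{countformula} involve only integral powers of $q$. Replace $q$ by $\bar{\mathbb{Q}}_l(-1)$, and the number of points on each stratum by the alternating sum of its cohomology. We obtain a power series over the Grothendieck ring of $l$-adic representations of $\mathrm{Gal}(\bar k/k)$. It factors uniquely as
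\[
\prod_\mu\ \sum_{i\geq0}\mathrm{Sym}^i(V_\mu)\,(z')^{i\mu}
\]
with virtual representations $V_\mu$. For almost all $v$, the Frobenius eigenvalues on $V_\mu$ are the numbers $\gamma q^{\mu\cdot\rho}$, with multiplicities $m(\mu,\gamma)$. By Chebotarev's theorem only finitely many $V_\mu$ are nonzero.

Let $V_{\mu,w}$ be the part of $V_\mu$ of weight $w$. Its Frobenius trace is $q^{w/2}f(v)$, where $f(v)$ ranges over a finite subset of a fixed cyclotomic field. This trace is rational: the series $\F_{x,\FF_{q^d}}$ have rational coefficients in the variables $z'$, and field automorphisms preserve weights.

If $w$ is odd, it follows that $f(v)=0$ at all places of degree one over large primes. These have density one, so $V_{\mu,w}=0$. If $w$ is even, the character of $V_{\mu,w}(w/2)$ is continuous and takes finitely many values, so it is locally constant. By linear independence of matrix coefficients, $V_{\mu,w}(w/2)$ is then a virtual Artin representation. We take it as $\sigma_{\mu,a}$, with $a=\mu\cdot\rho-w/2$. Its local factors are reciprocals of polynomials because $m(\mu,\gamma)\geq0$.
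\end{proof}

\section{Unique models and the proofs of Theorems~\ref{unique} and~\ref{maximal}}

We first describe the relevant orbits for a generalized Gelfand--Graev representation. Let $e\in\mathfrak g_{-2}$ be nilpotent, with a dominant Jacobson--Morozov grading, and let $\mathfrak l\subset\mathfrak g_1$ be Lagrangian for the form $(e,[\,\cdot\,,\cdot\,])$. Let $N$ have Lie algebra $\mathfrak n=\mathfrak l\oplus\mathfrak g_{\geq2}$, and let $\xi(\exp H)=(e,H)$. For $y\in X$, let $\mathfrak u_y$ be the nilradical of its stabilizer $\mathfrak p_y$ in $\mathfrak g$.

\begin{lemma}\label{richardson}
If $e$ lies in the Richardson orbit of $P$, then the relevant orbits are the orbits of the finitely many points $y$ with $e\in\mathfrak u_y$.
\end{lemma}

\begin{proof}
The point $y$ is relevant if and only if $e$ is orthogonal to $\mathfrak n\cap\mathfrak p_y$, that is, if and only if $e+\mathfrak n^\perp$ meets $\mathfrak u_y$. By \cite[Lemma 2.1]{gg}, each element of $e+\mathfrak n^\perp$ is $N$-conjugate to an element of the Slodowy slice at $e$. The space $\mathfrak u_y$ lies in the closure of the orbit of $e$, and this closure meets the slice only at $e$. So $y$ is relevant if and only if $\mathfrak u_y$ contains an $N$-conjugate of $e$. The moment map has finite fibers over the Richardson orbit.
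\end{proof}

If the moment map is birational, there is a single such $y$. This is the case when $e$ is even and $P$ has Lie algebra $\mathfrak g_{\geq0}$. Then $\bar P$ is conjugate to $P$, the point $y$ corresponds to $\mathfrak g_{\leq0}$, and its orbit is the open cell.

\begin{proof}[Proof of Theorem~\ref{unique}]
We first show that $\W_x$ is a polynomial, following \cite{cs}. Let $I$ be the universal degenerate principal series, consisting of functions with values in $\mathbb{C}[z^{\pm1}]$. Let $I'\subset I$ be the submodule of functions vanishing on the boundary of $xN(F)$ in $X(F)$. No point of this boundary is relevant. By the localization principle \cite[\S6]{bz}, the $(N(F),\psi\circ\xi)$-coinvariants of $I/I'$ vanish. So $\phi^\circ$ has the same image in the coinvariants of $I$ as some $\phi'\in I'$. The restriction of $\phi'$ to $xN(F)$ has compact support, so its integral $\W_x$ lies in $\mathbb{C}[z^{\pm1}]$. It is also a power series, so it is a polynomial.

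Hence each binomial $1-\gamma z^\mu$ in \eqref{factor} divides $Z^{-1}$. By \eqref{zdef} this forces $|\gamma|<1$, and so $|\gamma|\leq q^{-1/2}$. The same holds for the binomials $1-\gamma'z^{\mu'}$ attached to the relevant orbit on $P'\backslash G$, whose exponents we call $m'$.

Take $c=(1,\dots,1)$, an ordinary elliptic curve $C$ over $\FF_q$, and the section that is spherical at every place. Let $\mathcal E^*_P(t)$ be its Eisenstein series multiplied by the product of \eqref{zdef} over all places. Let $\zeta_C(T)$ be the zeta function of $C$, which satisfies $\zeta_C(1/qT)=\zeta_C(T)$. By the second statement of Lemma~\ref{nodenoms}, the functional equation reads $\mathcal E^*_P(t)=\mathcal E^*_{P'}(1/t)$. Take $(N,\xi)$-Fourier coefficients and unfold as in Section~\ref{eisenstein}. Only one orbit contributes on each side, so
\[
\prod_{\mu,\gamma}\zeta_C(\gamma\,t^{\mu\cdot c})^{m(\mu,\gamma)}=\prod_{\mu',\gamma'}\zeta_C(\gamma'\,t^{-\mu'\cdot c})^{m'(\mu',\gamma')}.
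\]
On each side no zero cancels against a pole, because no power of a Frobenius eigenvalue of $C$ is a power of $q$. The zeros on the left satisfy $|t|^{\mu\cdot c}=q^{-1/2}|\gamma|^{-1}\geq1$, while those on the right satisfy $|t|\leq1$. So all of them lie on the unit circle, and $|\gamma|=q^{-1/2}$ for every $\gamma$ that occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maximal}]
Write $[i]$ for the irreducible $i$-dimensional representation of $\mathfrak{sl}_2$. By Theorem~\ref{unique}, each factor $1-\varepsilon q^{-1/2}z^\mu$ divides $Z^{-1}$. Comparing absolute values of roots, we must have $n_{b,h}\neq0$ for some $b=2\mu(h+1)$. Coefficients of highest roots are at most $6$. So if $\mu\geq2$, then $\check{\mathfrak u}_4$ contains $[1]$, or $\check{\mathfrak u}_6$ contains $[1]$ or $[2]$. In Bourbaki's numbering, the only cases with $\check{\mathfrak u}_4\neq0$ are the following.
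\[
\begin{array}{c|cccccc}
 & F_4,\alpha_2 & E_7,\alpha_4 & E_8,\alpha_3 & E_8,\alpha_4 & E_8,\alpha_5 & E_8,\alpha_6\\ \hline
\check{\mathfrak u}_4 & [3] & [3] & [7] & [7]+[5]+[3] & [7]+[3] & [3]\\
\check{\mathfrak u}_6 & 0 & 0 & 0 & [5] & 0 & 0
\end{array}
\]
Hence only $\mu=1$ occurs, and it suffices to compute the coefficient of $z$.

By Proposition~\ref{count} we may work over $F=\FF_q((\varpi))$. Each coset in $N(F)/N(\OO)$ has a unique representative $u\in N(\FF_q[\varpi^{-1}])$ that equals $1$ at $\varpi=\infty$. It defines a map $\mathbb{P}^1\to X$ of degree $\log_q\|v\dot xu\|$, where $v$ is the vector in \eqref{norms}. The maps of degree one are parametrized lines through $x$.

For a long root, the lines through $x$ are the $M$-translates of the root line \cite{lm}, and this remains true in large characteristic. So the representatives of degree one are the $\exp(\varpi^{-1}H)$, with $H\neq0$ in the cone over $\mathcal L$. The index $2\rho$ of $X$ exceeds the dimension of the family of lines through a point by $2$, so $2\rho=\delta+2$. Summing the character over each line of the cone, the coefficient of $z$ in $Z\W_x$ is
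\begin{equation}\label{firstorder}
q^{-(\delta+2)/2}\big(q\,\#\mathcal L_e(\FF_q)-\#\mathcal L(\FF_q)\big)+\sum_hn_{1,h}\,q^{-h-1}.
\end{equation}

The same formula holds over every $\FF_{q^d}$, so it is an identity between Frobenius eigenvalues. By Theorem~\ref{unique} only those of absolute value $q^{-1/2}$ survive. The variety $\mathcal L_e$ is smooth, by Bertini's theorem and the fact that the $M$-orbit of $e$ is open. So the surviving terms come from $H^{\delta-1}(\mathcal L_e)$ and from $H^{\delta+1}(\mathcal L)\simeq H^{\delta-1}(\mathcal L)(-1)$. By the Lefschetz theorems they add up to $(-1)^{\delta-1}q^{-1/2}$ times the eigenvalues of $\sigma_e$. If $\delta$ is even, then $\sigma_e=0$ by Proposition~\ref{finite}. If $\delta$ is odd, we obtain the stated formula.
\end{proof}

We end with some examples. The last one shows that discreteness is needed.

\begin{example}
For the Siegel parabolic subgroup of $Sp_{2n}$, the variety $\mathcal L$ is $\mathbb{P}^{n-1}$ in its quadratic Veronese embedding, and $\mathcal L_e$ is a smooth quadric. So $\sigma_e$ is the discriminant character for even $n$ and is zero for odd $n$, which gives \eqref{siegel}. For $G_2$, the variety $\mathcal L$ is a twisted cubic and $\mathcal L_e=\mathrm{Spec}\,K$, which gives \eqref{gtwo}.
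\end{example}

\begin{example}
Representations with nonsolvable image can occur. Take $G=E_8$ and the node $\alpha_5$, so that $\mathcal L=\mathbb{P}^3\times\mathrm{Gr}(2,5)$ and $\delta=9$. Then $e$ is a $\mathbb{P}^3$ of alternating forms in five variables. Five of them have rank two, and they define an \'etale quintic algebra $K$. A form of rank four has $1+q+2q^2+2q^3+q^4+q^5$ isotropic planes, and a form of rank two has $q^4$ more. So $H^8(\mathcal L_e)$ consists of six trivial classes and the permutation representation of $K$, while $H^8(\mathcal L)$ has dimension seven. Hence $L(s,\sigma_e)=\zeta_K(s)/\zeta(s)$.
\end{example}

\begin{example}\label{elliptic}
Let $f$ be a smooth ternary cubic form, defining a curve $C_f$ of genus one. Let $N=\mathbb{G}_a^3$ act by translation on the $8$-dimensional space spanned by $f$ and all its partial derivatives. Take $G=SL_8$, $X=\mathbb{P}^7$, $\xi=0$, and let $x$ be the line through $f$. Every orbit is relevant and has dimension at most $3$, so none is discrete. For almost all $v$,
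\begin{align*}
\W_x(s)&=\int_{F^3}\max\big(1,\|y\|,\|\nabla f(y)\|,|f(y)|\big)^{-s-4}\,dy\\
&=1+(q-1)\,\#C_f(\FF_q)\,q^{-2(s+4)}+\cdots.
\end{align*}
The second term involves $H^1(C_f)$, so the conclusion of Theorem~\ref{main} fails.
\end{example}

\end{document}
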